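\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\Pat}{\mathsf{Pat}}
\newcommand{\Area}{\mathsf{Area}}
\newcommand{\Stack}{\mathsf{Stack}}
\newcommand{\Conn}{\mathsf{Conn}}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}

\title[Bound states of Potts interfaces]{Mesons, baryons and higher bound states of the planar Potts model in a weak magnetic field}
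\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $q$-state Potts model on $\Z^2$ below its transition temperature, in a weak field $h$ that favours one colour. The field is expected to confine interfaces into bound states, called mesons when there are two constituents and baryons when there are three. For every $q\ge3$ and every temperature in the ordered phase, we determine the low-lying masses in each non-trivial representation of the remaining symmetry group. The representation fixes the number $r$ of constituents, which can be any integer from $2$ to $q-1$. The masses equal $r\tau$ plus a correction of order $h^{2/3}$, given by the spectrum of $r$ impenetrable particles in a linear potential. The proof rests on the entropic repulsion of subcritical FK clusters.
\end{abstract}

\tableofcontents

\section{Introduction}

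An interface of a planar spin system can be read as the world line of a particle, called a \emph{kink}. A magnetic field that favours one phase penalises the other phases in proportion to the area they cover. Kinks then attract each other with a force that does not decay with distance. For the Ising model, McCoy and Wu \cite{MW} predicted that pairs of kinks form a ladder of bound states, with masses given by the zeros of the Airy function.

With $q\ge3$ colours, several unfavoured phases can lie next to each other, and the problem involves more than two bodies. Delfino and Grinza \cite{DG} predicted that the Potts model in a field has three-kink \emph{baryons} as well as two-kink \emph{mesons}. Rutkevich derived weak-field expansions for the mesons \cite{R10} and, when $q=3$, for the baryons \cite{R15}. Numerical studies include \cite{LTD,LT}. These works concern the field theory describing the critical region, and they are not rigorous. A proof on the lattice has to explain why kinks behave as impenetrable particles, although their microscopic interaction can be attractive.

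On the mathematical side, a single interface is described by the Ornstein--Zernike theory \cite{CIV,OV}. Ioffe, Ott, Velenik and Wachtel \cite{IOVW} proved that a Potts interface is repelled by a wall. D'Alimonte \cite{DA} proved that $r$ long subcritical FK clusters, conditioned to be distinct, converge to non-intersecting Brownian bridges; the Bernoulli case with $r=2$ goes back to \cite{CIL}. A related result holds for wetting at the discontinuous transition \cite{DGO}. All these results are at zero field. In a field, the closest works concern the Ising model: the Ferrari--Spohn limit of one interface along a wall \cite{IOSV}, and the sharp decay of correlations at fixed $h>0$ \cite{Ott}. The latter paper lists correlations of the Potts model in a field as an open problem. We know of no earlier rigorous derivation of the weak-field Potts masses, nor of a bound state of three or more kinks in this model.

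In this work we compute these masses in every non-trivial symmetry sector. The main tool is the idea behind \cite{DA}: monotonicity compares distinct FK clusters with independent ones \emph{from both sides}, so that their attraction is invisible on the diffusive scale. We apply it to clusters that wind around a cylinder. The resulting partition function turns out to be a trace of the transfer matrix, and we compute it with its exact constant. This gives all the low-lying masses, with their multiplicities.

\subsection{Definitions of the transfer matrix and the limiting operator}

\subsubsection{The Potts model}
Fix an integer $q\ge3$ and $\beta>\beta_c=\log(1+\sqrt q)$. On a finite graph, the Potts model with field $h\ge0$ gives to a colouring $\sigma$ with values in $\{1,\dots,q\}$ the weight
\[
\prod_{uv}e^{-\beta\1\{\sigma_u\ne\sigma_v\}}\prod_ue^{h\1\{\sigma_u=1\}}.
\]
The transfer matrix on the ring $\Z_L$ is
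\[
T(\sigma,\sigma')=\exp\Big(\tfrac12U(\sigma)-\beta\sum_i\1\{\sigma_i\ne\sigma_i'\}+\tfrac12U(\sigma')\Big),
\]
where $U(\sigma)$ is the logarithm of the weight of $\sigma$ on the ring. It is positive definite. Let $Q$ be $T$ divided by its largest eigenvalue. It commutes with the rotation $S$ of the ring and with the group $\mathfrak S$ of permutations of $\{2,\dots,q\}$.

Call a partition $\alpha$ of an integer $j\ge1$ \emph{admissible} if $j+\alpha_1\le q-1$. Let $[\alpha]$ be the irreducible representation of $\mathfrak S$ with Young diagram $(q-1-j,\alpha_1,\alpha_2,\dots)$. Every non-trivial irreducible representation is of this form. Write $d_\alpha$ for the number of standard Young tableaux of shape $\alpha$.

\begin{definition}[Energies in a sector]
Decompose the $[\alpha]$-isotypic part of $\ker(S-1)$ into copies of $[\alpha]$ on which $Q$ is scalar. We write these scalars as $e^{-E^\alpha_{k,L}}$, with $E^\alpha_{1,L}\le E^\alpha_{2,L}\le\cdots$.
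\end{definition}

Three constants of the zero-field model enter the result. The first is the surface tension $\tau>0$ in the direction of an axis. The second is the curvature $\chi>0$ of the Wulff shape in that direction, which is also the diffusivity of an interface \cite{IOVW}. The third is the density $\theta>0$ of the infinite FK cluster, that is, the spontaneous magnetisation.

\subsubsection{Impenetrable particles in a linear potential}
For $r\ge2$, consider the Hamiltonian $-\frac12\sum_i\partial_{x_i}^2+(x_r-x_1)$ on $\{x_1<\dots<x_r\}$, at total momentum zero. In terms of the gaps $b_i=x_{i+1}-x_i$, it reads
\[
\mathcal H_r=-\sum_{i=1}^{r-1}\partial_{b_i}^2+\sum_{i=1}^{r-2}\partial_{b_i}\partial_{b_{i+1}}+\sum_{i=1}^{r-1}b_i\qquad\text{on }L^2\big((0,\infty)^{r-1}\big).
\]
We impose Dirichlet boundary conditions. The spectrum is discrete, and we list it with multiplicity as $\epsilon_{r,1}\le\epsilon_{r,2}\le\cdots$.

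\medskip\noindent\textbf{Notation and conventions.}
The constants $c,C>0$ depend only on $q,\beta,\alpha$ and may change from line to line. The integer $n$ is always large, and $R=\lceil\log^2n\rceil$. We write $n^{-\infty}$ for a quantity that is $O(n^{-K})$ for every $K$. The number of vertices of a graph $G$ is $|G|$, and $B_k(u)$ is the box of radius $k$ around $u$.

\subsection{Exposition of the results}

\begin{theorem}\label{thm:main}
Let $q\ge3$ and $\beta>\beta_c$. Let $\alpha$ be an admissible partition of $j$, and set $r=j+1$. For every $k\ge1$ and every sufficiently small $h>0$, the mass
\[
m_k^\alpha(h)=\lim_{L\to\infty}E^\alpha_{k,L}
\]
exists. Moreover, as $h\downarrow0$,
\[
m_k^\alpha(h)=r\tau+\epsilon_{r,\lceil k/d_\alpha\rceil}\,(\chi\theta^2)^{1/3}\,h^{2/3}+o(h^{2/3}).
\]
\end{theorem}

\begin{remark}
The partition $\alpha=(1)$ gives mesons, and the numbers $-\epsilon_{2,k}$ are the zeros of the Airy function. The partition $(1,1)$, admissible for $q\ge4$, and the partition $(2)$, admissible for $q\ge5$, give baryons. Their masses come from the three-body problem with linear potential considered in \cite{R15}. The sign representation gives bound states of $q-1$ kinks. The theorem includes $q>4$, where the transition is discontinuous.
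\end{remark}

The masses are the only possible low decay rates of correlations in infinite volume.

\begin{corollary}\label{cor}
Let $f$ be a real function of finitely many spins of the column $\{0\}\times\Z$, lying in the $[\alpha]$-isotypic component. Let $f_z$ be its translate by $z$. Fix $K$, let $h>0$ be small, and let $\mu$ be a local limit of the Potts measures on $\Z\times\Z_L$ as $L\to\infty$. There are $A_1,\dots,A_K\ge0$ such that, as $n\to\infty$,
\[
\sum_{y\in\Z}\mu\big[f\,f_{(n,y)}\big]=\sum_{k=1}^KA_k\,e^{-m_k^\alpha(h)n}+O\big(e^{-m^\alpha_{K+1}(h)n}\big).
\]
\end{corollary}

\begin{remark}
We do not treat the trivial representation. For $q=3$, three-kink states share their sectors with excited mesons, so the baryons of that model are not covered. We also make no claim that a given observable has $A_k\ne0$.
\end{remark}

\subsection{Background on the random-cluster model}

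We refer to \cite{Gri} for the standard facts below.

\medskip\noindent\textbf{Coupling with the spins.}
Open each monochromatic edge with probability $p=1-e^{-\beta}$. Join each site of colour $1$ to an extra vertex, the \emph{ghost}, with probability $1-e^{-h}$. The open edges form a random-cluster model on the enlarged graph. It satisfies the FKG inequality, the spatial Markov property and the comparison of boundary conditions. Fixing a spin to $1$ amounts to wiring it to the ghost. Given all the other edges, a ghost edge is open with probability at least $c\min(h,1)$.

A \emph{cluster} is a component of open lattice edges. It is \emph{pale} if its colour is not $1$. Given the lattice edges, clusters are coloured independently, with weight $e^{h|G|}$ for colour $1$ and weight $1$ for each other colour. Hence a cluster $G$ is pale with conditional probability at most
\begin{equation}\label{eq:pale}
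qe^{-h|G|}.
\end{equation}

\noindent\textbf{Duality.}
Dual edges cross closed edges, and we identify the dual lattice with $\Z^2$. At $h=0$ they form a subcritical random-cluster model, with a parameter $p^*$. The letter $\phi$ always refers to this model: $\phi$ is its infinite-volume measure, and $\phi^0_D,\phi_D^1$ are its free and wired measures on $D$. We use
\begin{equation}\label{eq:decay}
\phi^1_{B_k}[0\leftrightarrow\partial B_k]\le Ce^{-ck},\qquad\phi[0\leftrightarrow z]\le e^{-\tau\|z\|_\infty}.
\end{equation}
The first bound is from \cite{BD,DRT}, and the second follows from subadditivity and symmetry. We also use ratio mixing \cite{Ale}. If $A$ is increasing and depends on a rectangle $D$, and $D'$ is $D$ enlarged by $k\ge C\log|D|$ on every side, then
\begin{equation}\label{eq:mix}
\phi^1_{D'}[A]\le2\phi[A].
\end{equation}

\noindent\textbf{Cylinders and tori.}
On the cylinder $\Z^2/a\Z$, with $a=(a_1,a_2)$ and $a_1\ge n$, the \emph{height} of $u$ is $u_2-u_1a_2/a_1$. Let $\Lambda_a$ be the set of sites of height in $[-M,M]$, where $M=n^{14}$. Let $\mu_{a,h}$ be the joint law of spins and edges on $\Lambda_a$, with colour $1$ and open edges outside. Let $\Lambda_a^*$ consist of the dual edges crossing an edge that touches $\Lambda_a$. We write $\phi_a$ for the limit of the free dual measures on the infinite cylinder. A connected subgraph of a cylinder or a torus is \emph{winding} if it contains a non-contractible cycle.

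\medskip\noindent\textbf{Domination.}
Take any of these measures, or the Potts measure on a torus, with any $h\ge0$. We may condition on some dual clusters, or on some spins being $1$. For a rectangle $D$ that embeds in the graph,
\begin{equation}\tag{DOM}\label{DOM}
\begin{gathered}
\text{given the edges outside $D$, the undiscovered dual edges of $D$}\\
\text{are stochastically dominated by $\phi^1_D$.}
\end{gathered}
\end{equation}
Indeed, removing the ghost and the outside wirings favours dual edges, and leaves the measure $\phi_D^1$. A discovered dual cluster then acts on the rest as a free boundary. By \eqref{eq:decay}, \eqref{DOM} and the usual block argument, the dual cluster of a given vertex has at least $k$ vertices with probability at most
\begin{equation}\label{eq:vol}
Ce^{-ck}.
\end{equation}

\begin{lemma}[Rough bound]\label{lem:rough}
Let $s$ be the smallest sup-norm of a non-zero period of the cylinder or torus, and assume that $s$ is large. Under any conditioning allowed in \eqref{DOM}, a given dual vertex lies on an undiscovered non-contractible dual cycle with probability at most $s^Ce^{-\tau s}$. Consequently, the expected number of $k$-tuples of distinct dual clusters having such a cycle through a given set of $v$ vertices is at most $(vs^Ce^{-\tau s})^k$.
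\end{lemma}

\begin{proof}
Lift the cycle to a path starting from the vertex. Stop the path when the larger side of its bounding box reaches $s-C\log s$. It then crosses one of at most $s^2$ squares of that side, and the enlargements of these squares embed. Apply \eqref{DOM}, \eqref{eq:mix} and \eqref{eq:decay}. For the last claim, discover the clusters one at a time.
\end{proof}

\subsection{Outline of the proof}

The sum $\sum_ke^{-nE^\alpha_{k,L}}$ is an average of partition functions on tori, twisted by elements of $\mathfrak S$. In the random-cluster representation, the average cancels every configuration with too few winding pale clusters. The leading term comes from $j$ adjacent pale clusters, which are bordered by $r=j+1$ dual clusters.

We compute this term for $n$ of order $h^{-2/3}$. The field then acts as a weight on the area between the outermost dual clusters. The comparison with independent clusters replaces them by $r$ ordered Brownian bridges, and the Feynman--Kac formula produces the heat trace of $\mathcal H_r$.

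This identifies the energies when $L$ is a power of $1/h$. To let $L\to\infty$ at fixed $h$, we show that the traces hardly depend on $L$. A lemma on power sums turns this into a statement about each eigenvalue.

\subsection{Organization of the paper}

Section~\ref{sec:single} treats one winding dual cluster, and Section~\ref{sec:product} treats $r$ independent ones. Section~\ref{sec:stack} transfers the result to the Potts measure in a field. Section~\ref{sec:spectrum} proves Theorem~\ref{thm:main} and Corollary~\ref{cor}. The lemma on power sums is independent of the model and is proved in the Appendix. From now on $\alpha$, $j$ and $r$ are fixed. In Sections~\ref{sec:single}--\ref{sec:stack} we take $x=(n,y)$ with $|y|\le2n$, and all estimates are uniform in $y$.

\section{Ornstein--Zernike theory for a single winding cluster}\label{sec:single}

This section concerns the dual model only. For a finite connected graph $G$, let $w(G)$ and $w_x(G)$ be the probabilities that $G$ is a cluster under $\phi$ and under $\phi_x$.

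\subsection{Cone-points and the planar representation}

Let $\mathcal Y=\{u:|u_2|\le u_1\}$. A vertex $u$ of a connected graph $G\subset\Z^2$ is a \emph{cone-point} if all vertices of $G$ lie in $u+(\mathcal Y\cup-\mathcal Y)$. Cutting $G$ at two cone-points gives a \emph{left-confined}, a \emph{diamond-confined} and a \emph{right-confined} part. Conversely, such parts can be concatenated. A vertex of a part is a cone-point of the concatenation if and only if it is a cone-point of that part. The \emph{profile} of $G$ is $\Gamma_G(t)=\max\{u_2:(t,u_2)\in G\}$, interpolated linearly.

Let $\Q_N$ give mass $e^{\tau N}w(G)$ to each pair $(G,z)$ such that $G$ is connected, contains $0$ and $z$, and $z_1=N$.

\begin{theorem}[\cite{CIV,OV}; see {\cite[Section 2]{IOVW}}]\label{thm:OZ}
There are finite positive measures $\rho_L,\rho_R$ on marked left- and right-confined graphs, and a probability measure $\mathbf p$ on diamond-confined graphs, with the following properties.
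\begin{itemize}
\item The displacement of a piece has exponential tails under all three measures.
\item Under $\mathbf p$, the displacement $X$ is aperiodic, with $X_1\ge1$, $\E X_2=0$ and $\E X_2^2=\chi\E X_1$.
\item Restrict $\sum_{k\ge0}\rho_L\otimes\mathbf p^{\otimes k}\otimes\rho_R$ to words with horizontal displacement $N$. Its image under concatenation is within $Ce^{-cN}$ of $\Q_N$ in total variation.
\end{itemize}
\end{theorem}

The references state this for each endpoint $z$ in a cone around the axis. We have summed over $z$; the other endpoints carry exponentially small mass on both sides.

Let $U_z$ be the restriction of $\sum_k\mathbf p^{\otimes k}$ to words with displacement $z$, and let $\mathsf m=\E X_1$. Let $g$ be the centred Gaussian density of variance $\chi$. Let $B^s$ be the Brownian bridge from $0$ to $s$ on $[0,1]$ with diffusivity $\chi$. Put $\widehat\Gamma(t)=n^{-1/2}\Gamma(nt)$. The renewal theorem, the local limit theorem and the invariance principle for bridges give
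\begin{equation}\label{eq:RW}
\begin{gathered}
\sum_yU_{(n,y)}[1]\to\mathsf m^{-1},\qquad U_{(n,y)}[1]\le Cn^{-1/2},\\
\sqrt n\,U_{(n,y)}[F(\widehat\Gamma)]\to\mathsf m^{-1}g(s)\,\E F(B^s)\quad\text{if }y/\sqrt n\to s,
\end{gathered}
\end{equation}
for bounded continuous $F$.

A winding graph $G$ on the cylinder lifts to a connected $x$-periodic graph $\widetilde G\subset\Z^2$. We use this lift to define the profile of $G$. Call $G$ \emph{regular} if any $R$ consecutive columns contain a cone-point of $\widetilde G$. In that case $|G|\le CnR$, and every winding subgraph of $G$ stays within distance $CR$ of the profile of $G$. Define
\[
\nu_x(G)=q^{-1}e^{\tau n}w_x(G)\qquad\text{for winding $G$ with }\Gamma_G(0)=0.
\]

\begin{proposition}\label{prop:single}
The following hold.
\begin{enumerate}
\item[(i)] $\nu_x[G\text{ is not regular}]=n^{-\infty}$.
\item[(ii)] $\nu_x[1]\le Cn^{-1/2}$ and $\sum_{|y|\le2n}\nu_{(n,y)}[1]\le1+o(1)$.
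\item[(iii)] If $y/\sqrt n\to s$ and $F$ is bounded and continuous, then $\sqrt n\,\nu_x[F(\widehat\Gamma)]\to g(s)\,\E F(B^s)$.
\end{enumerate}
\end{proposition}

The exact constant in (iii) is what will fix the multiplicities in Theorem~\ref{thm:main}.

\subsection{Regularity}

\begin{proof}[Proof of Proposition~\ref{prop:single}(i)]
Let $k=\lceil C\log n\rceil$. For $i=0,1$, let $D_i$ be the rectangle
\[
\{u:|u_1-in/2|\le n/2-k,\ |u_2|\le n^3\}.
\]
Let $\mathcal K_i$ be the union of the clusters of diameter at least $n/7$ in the configuration restricted to $D_i$. Call $D_i$ \emph{bad} if it is crossed from left to right and one of the following holds:
\begin{itemize}
\item the vertical extent of $\mathcal K_i$ exceeds $n^{3/4}$;
\item some $R$ consecutive columns of $D_i$ contain no point $u$ with $\mathcal K_i\subset u+(\mathcal Y\cup-\mathcal Y)$.
\end{itemize}
This event is increasing.

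We first bound its probability in the plane. Apply Theorem~\ref{thm:OZ} to the cluster of a crossing, summing over its starting point. Except on an event of probability $n^{-\infty}e^{-\tau n}$, all pieces have displacement at most $R/2$, and the part of the cluster in $D_i$ has vertical extent at most $n^{3/4}$. Given this cluster, another cluster of diameter at least $n/7$ meets $D_i$ with probability at most $n^Ce^{-cn}$. So $D_i$ is bad with $\phi$-probability $n^{-\infty}e^{-\tau n}$. By \eqref{DOM} and \eqref{eq:mix}, the same is true under $\phi_x$.

Now let $G$ be a winding cluster containing the origin. By \eqref{eq:vol} we may assume $|G|\le n^2$. Then $\widetilde G$ crosses both rectangles, and its vertices within $n/3$ of column $in/2$ belong to $\mathcal K_i$. Suppose that neither rectangle is bad. Then $\widetilde G$ has vertical extent at most $2n^{3/4}$ over the columns $[-n/3,5n/6]$, which cover more than a period.

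Up to periodicity, any $R$ consecutive columns lie within $n/4+R$ of one of the two central columns. They contain a point $u$ whose double cone contains the corresponding $\mathcal K_i$. It therefore contains all vertices of $\widetilde G$ at horizontal distance at most $n/13$ from $u$. A vertex at larger horizontal distance $d$ is at vertical distance at most $Cn^{3/4}(1+d/n)\le d$. Hence $u$ is a cone-point of $\widetilde G$.
\end{proof}

\subsection{From the plane to the cylinder}

Let $v=p^*/(1-p^*)$, and let $\overline G$ be the set of edges touching a vertex of $G$. From the definition of the random-cluster weights,
\begin{equation}\label{eq:weight}
w(G)=q^{1-|G|}\,v^{|E(G)|}\,\phi[\overline G\text{ is closed}],
\end{equation}
and the same identity holds for $w_x$ and $\phi_x$.

\begin{lemma}\label{lem:local}
There is a function $\kappa(G,u)\in[c,C]$, depending only on $(G-u)\cap B_{R/2}(0)$, such that
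\[
w(G)=(1+n^{-\infty})\,q\prod_{u\in G}\kappa(G,u)\qquad\text{whenever }|G|\le n^4.
\]
The same formula holds for $w_x$, with the product taken over one period of the lift.
\end{lemma}

\begin{proof}
Let $\phi^t$ be the measure in which the weight $v$ is replaced by $tv$ on $\overline G$. Let $\pi_t(e)$ be the $\phi^t$-probability that the endpoints of $e$ are connected without using $e$. Differentiating in $t$ gives
\[
\log\phi[\overline G\text{ is closed}]=-\sum_{e\in\overline G}\int_0^1\Big(\frac{v\,\pi_t(e)}{1+tv}+\frac{v(1-\pi_t(e))}{q+tv}\Big)\,dt.
\]
Replace $\pi_t(e)$ by its value in the free box of radius $R/4$ around $e$. Lowering weights preserves the first bound in \eqref{eq:decay}, so the monotone coupling shows that the error is at most $Ce^{-cR}$. This holds in the plane and on the cylinder. Now share the term of each edge equally among its endpoints in $G$, and use \eqref{eq:weight}.
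\end{proof}

The next argument is modelled on the classical relation between periodic orbits and return probabilities for one-dimensional Gibbs measures.

\begin{proof}[Proof of Proposition~\ref{prop:single}(ii) and (iii)]
For a column $t$, take the last cone-point of $G$ in a column $\le t-R$ and the first one in a column $\ge t+R$. The \emph{pattern} $\Pat_t(G)$ is the part of $G$ between them, translated by $-(t,\Gamma_G(t))$. Let $\mathcal P$ be the set of patterns contained in the columns $[-2R,2R]$. Then $|\mathcal P|\le e^{CR^2}$, and regular clusters have their patterns in $\mathcal P$.

For every $P\in\mathcal P$,
\begin{equation}\label{eq:patlow}
\Q_{2n}[\Pat_n=P]\ge e^{-CR^2}.
\end{equation}
To see this, insert $P$ at a cone-point of a slightly shorter cluster. Clusters with a cone-point in the required column have mass at least $c$, by the renewal theorem. By Lemma~\ref{lem:local}, the insertion costs a factor at least $e^{-CR^2}$. Here and below, \eqref{eq:vol} lets us discard graphs with more than $n^3$ vertices.

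\emph{Gluing.} Let $(G,z)$ satisfy $z_1=2n$ and $\Pat_n(G)=P$. Let $G_0$ be winding, with $\Gamma_{G_0}(0)=0$ and $\Pat_0(\widetilde G_0)=P$. As concatenations,
\[
G=G_-\circ P\circ G_+,\qquad\widetilde G_0=\cdots\circ P\circ P'\circ P\circ P'\circ\cdots.
\]
Set $G'=G_-\circ P\circ P'\circ P\circ G_+$ and $z'=z+x$. This is a bijection onto the set
\[
\mathcal G_{P,y}=\{(G',z'):z_1'=3n,\ \Pat_n=\Pat_{2n}=P,\ \Gamma(2n)-\Gamma(n)=y\}.
\]
Vertices of $G'$ in the columns $[n,2n)$ have the same neighbourhoods of radius $R/2$ as in $\widetilde G_0$. The other vertices have the same neighbourhoods as in $G$. By Lemma~\ref{lem:local}, $w(G')=(1+o(1))\,w(G)\,w_x(G_0)/q$. For bounded $F\ge0$ we obtain
\begin{equation}\label{eq:glue}
\nu_x[F;\Pat_0=P]\;\Q_{2n}[\Pat_n=P]=(1+o(1))\,\Q_{3n}[F;\mathcal G_{P,y}]+O(e^{-cn}).
\end{equation}
On the right, $F$ is evaluated on the rescaled increments of the profile over $[n,2n]$.

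\emph{Renewal.} Put $K=R^3$. Words with a piece of displacement larger than $K$ have mass $O(e^{-cK})$, and we discard them. The \emph{block} at column $t$ is the sequence of pieces from the last junction in a column $\le t-2R$ to the first junction in a column $\ge t+2R$. We record it with its horizontal position relative to $t$, up to vertical translation. It determines the event $\{\Pat_t=P\}$.

Let $\mathbf p(b)$ be the product of the weights of the pieces of a block $b$. Before any discarding, the sum of $\mathbf p(b)$ over all blocks is $\sum_{i\ge0}\mathbf p[X_1>i]=\mathsf m$. Define
\[
\mathsf a(P)=\mathsf m^{-1}\sum_{b\text{ with pattern }P}\mathbf p(b).
\]
Then $\sum_{P\in\mathcal P}\mathsf a(P)\to1$, since a block whose pieces have displacement at most $R$ has its pattern in $\mathcal P$.

Apply the renewal theorem to the words before the first block and after the last one. With $A=\rho_L[1]\rho_R[1]/\mathsf m$, and for bounded Lipschitz $F$, we find
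\begin{align*}
\Q_{2n}[\Pat_n=P]&=(1+o(1))\,A\,\mathsf a(P),\\
\Q_{3n}[F;\mathcal G_{P,y}]&=A\,\mathsf a(P)^2\,\mathsf m\,\big(\overline U_x[F]+o(1)\overline U_x[1]\big)+O(e^{-cK}).
\end{align*}
In the first line, \eqref{eq:patlow} absorbs the discarded mass. In the second, $\overline U_x$ is an average of the measures $U_{x-z}$ over $\|z\|_\infty\le CK$, with weights that do not depend on $y$.

Insert both lines in \eqref{eq:glue} and sum over $P$. The additive errors total $e^{CR^2}O(e^{-cK})=n^{-\infty}$. Statements (ii) and (iii) now follow from \eqref{eq:RW} and (i).
\end{proof}

\section{Scaling limit for the product measure}\label{sec:product}

For a tuple $\bC=(C_1,\dots,C_r)$ of winding graphs with profiles $\Gamma_1,\dots,\Gamma_r$, set
\[
\Area(\bC)=\sum_{i=0}^{n-1}\big(\Gamma_r(i)-\Gamma_1(i)\big).
\]
For $t>0$ and $\ell\in\mathbb R$, define
\[
I_x(t,\ell)=q^{-r}e^{r\tau n}\sum_{\bC}e^{-t\Area(\bC)}\prod_{i=1}^rw_x(C_i).
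\]
The sum runs over regular tuples with $\Gamma_1(0)=0$ and $\min(\Gamma_{i+1}-\Gamma_i)\ge\ell$ for every $i<r$.

\begin{proposition}\label{prop:product}
If $t_nn^{3/2}\to\lambda>0$ and $|\ell_n|\le n^{1/4}$, then
\[
\sum_{|y|\le2n}I_{(n,y)}(t_n,\ell_n)\longrightarrow\sum_{k\ge1}\exp\big(-\epsilon_{r,k}\,\chi^{1/3}\lambda^{2/3}\big).
\]
\end{proposition}

\begin{proof}
Fix the shapes of the graphs and sum over their vertical positions. Raising one gap by a unit adds $n$ to the area, so each of the $r-1$ sums is geometric with ratio $e^{-t_nn}$. Since $t_nn\sim\lambda n^{-1/2}$ and $t_nn\ell_n\to0$, we get
\[
I_x(t_n,\ell_n)=(1+o(1))\,n^{(r-1)/2}\,\nu_x^{\otimes r}\big[\Psi_{t_nn^{3/2}}(\widehat\Gamma_1,\dots,\widehat\Gamma_r);\text{ all regular}\big].
\]
Here, with $f_i=\varphi_{i+1}-\varphi_i$,
\[
\Psi_\lambda(\varphi_1,\dots,\varphi_r)=\prod_{i=1}^{r-1}\lambda^{-1}\exp\Big(-\lambda\int_0^1(f_i-\min f_i)\Big).
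\]
This functional is bounded and continuous. If $y/\sqrt n\to s$, Proposition~\ref{prop:single} gives
\[
\sqrt n\,I_x(t_n,\ell_n)\to g(s)^r\,\E\Psi_\lambda.
\]
The expectation is over $r$ independent bridges, and does not depend on $s$.

Part (ii) of the same proposition gives $I_x(t_n,\ell_n)\le C_\lambda\nu_x[1]$. Parts (ii) and (iii) together show that the sum of $\nu_x[1]$ over $|y|>K\sqrt n$ is small when $K$ is large. The sum in the statement therefore converges to $\int g^r\cdot\E\Psi_\lambda$.

Consider the gap process of $r$ independent Brownian motions of diffusivity $\chi$. Its transition density at time $1$, on the diagonal, equals $\int g^r$. Moreover,
\[
\Psi_\lambda=\int_{\mathbb R^{r-1}}\1\{b_i+f_i>0\text{ for all }i\}\exp\Big(-\lambda\sum_i\int_0^1(b_i+f_i)\Big)\,db.
\]
By the Feynman--Kac formula, the limit is the heat trace at time $1$ of the gap Hamiltonian with diffusivity $\chi$ and slope $\lambda$. Rescaling $b$ by $(\chi/\lambda)^{1/3}$ turns this operator into $\chi^{1/3}\lambda^{2/3}\mathcal H_r$.
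\end{proof}

\section{Stacks of interfaces in the Potts measure}\label{sec:stack}

Write $\Lambda=\Lambda_x$ and $\mu_h=\mu_{x,h}$. Winding clusters and winding dual clusters alternate from the bottom of the cylinder to the top. The outside of $\Lambda$ counts as having colour $1$.

\begin{definition}[Stack]
A \emph{stack} is a run of exactly $j$ consecutive pale winding clusters, preceded and followed by a winding cluster of colour $1$. It is bordered and separated by $r$ winding dual clusters $\bD=(D_1,\dots,D_r)$, listed from the bottom. Its \emph{root} is $\Gamma_{D_1}(0)$. We write $\Stack_{\bD}$ for the event that $\bD$ is the tuple of a stack.
\end{definition}

Let $H=\lfloor M/8\rfloor$, and let $\mathcal N$ be the number of stacks with root in $[0,H)$. Define
\[
W(x)=(q-1)^{-j}H^{-1}\mu_h[\mathcal N].
\]
By Lemma~\ref{lem:rough}, for every $h\ge0$,
\begin{equation}\label{eq:Wrough}
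0\le W(x)\le n^Ce^{-r\tau n}.
\end{equation}
The aim of this section is the following result.

\begin{proposition}\label{prop:stack}
If $n\to\infty$ and $hn^{3/2}\to\eta>0$, then
\[
e^{r\tau n}\sum_{|y|\le2n}W(n,y)\longrightarrow\sum_{k\ge1}\exp\big(-\epsilon_{r,k}\,(\chi\theta^2\eta^2)^{1/3}\big).
\]
\end{proposition}

\subsection{Comparison with the product measure}

Write $\phi^0_{\Lambda^*}(\bD)$ for the probability that $D_1,\dots,D_r$ are distinct clusters. The next lemma is our version of the two-sided comparison in \cite[Section 4]{DA}. The lower bound is the FKG argument given there. For the upper bound, we make the observable increasing by maximising it over subgraphs. This loses no multiplicative constant.

\begin{lemma}\label{lem:compare}
\leavevmode
\begin{enumerate}
\item[(i)] If the graphs $C_i$ are at mutual distance at least $2$ and $\overline{C_i}\subset\Lambda^*$, then $\phi^0_{\Lambda^*}(\bC)\ge\prod_iw_x(C_i)$.
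\item[(ii)] Let $F$ be a function of $r$ winding subgraphs of $\Lambda^*$, with values in $[0,1]$. Let $\widehat F(\bC)$ be the maximum of $F(G_1,\dots,G_r)$ over $G_i\subset C_i$, or $0$ if no such tuple exists. Then
\[
\sum_{\bD}\phi^0_{\Lambda^*}(\bD)F(\bD)\le\sum_{\bC}\widehat F(\bC)\prod_iw_x(C_i)+n^Ce^{-(r+1)\tau n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), factor the probability as in \eqref{eq:weight}. The events $\{\overline{C_i}\text{ is closed}\}$ are decreasing. They are positively correlated, and each is at least as likely under $\phi^0_{\Lambda^*}$ as under $\phi_x$.

We prove (ii) by induction on $r\ge1$, for the free measure on any subgraph $D$ of $\Lambda^*$. Let $r=1$, and let $N$ be the number of winding clusters in $\omega$. The sum of $F$ over these clusters is at most
\[
\max_{G\subset\omega}F(G)+N(N-1).
\]
The second term has expectation at most $n^Ce^{-2\tau n}$, by Lemma~\ref{lem:rough}. The first term is increasing in $\omega$. Its expectation is thus at most the one under $\phi_x$, which is at most $\sum_{C_1}w_x(C_1)\widehat F(C_1)$.

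For $r>1$, condition on $D_1$. The rest of the configuration has the free law on the complement of $D_1$. By induction, the conditional sum is at most $f(D_1)+n^Ce^{-r\tau n}$, where
\[
f(G)=\sum_{C_2,\dots,C_r}\ \max_{G_i\subset C_i}F(G,G_2,\dots,G_r)\prod_{i\ge2}w_x(C_i).
\]
Lemma~\ref{lem:rough} gives $\|f\|_\infty\le n^Ce^{-(r-1)\tau n}$, and bounds the expected number of choices of $D_1$ by $n^Ce^{-\tau n}$. Apply the case $r=1$ to $f/\|f\|_\infty$. Finally, bound the maximum over $G$ of the sum by the sum of the maxima.
\end{proof}

\subsection{The field as an area tilt}

Let $M_k(h')$ be the probability that the origin has colour $1$ in the box $B_k(0)$, with colour $1$ outside and field $h'\ge0$.

\begin{lemma}[Screening]\label{lem:screen}
Let $k\le n/4$ and $B_k(u)\subset\Lambda$. For every $h'\ge0$ and every set $\Delta$ disjoint from $B_k(u)$,
\[
M_k(h')-n^Ce^{-ck}\le\mu_{h'}[\sigma_u=1]\le\mu_{h'}[\sigma_u=1\mid\sigma_\Delta\equiv1]\le M_k(h').
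\]
On the torus $\Z_{n'}\times\Z_L$, with $n'\in\{n,2n\}$ and $L\ge n^2$, the probability of $\{\sigma_u=1\}$ differs from $M_k(h')$ by at most $L^Ce^{-ck}+e^{-c\min(h',1)L}$.
\end{lemma}

\begin{proof}
The probability of $\{\sigma_u=1\}$ is an increasing affine function of the probability that $u$ is connected to the ghost. The upper bounds therefore follow from the comparison of boundary conditions.

For the lower bound, look for the outermost open circuit surrounding $B_{k/2}(u)$ in $B_k(u)$. Suppose that it exists and is connected, without using its interior, to the ghost or to the outside of $\Lambda$. Then the conditional probability of $\{\sigma_u=1\}$ is at least $M_k(h')$.

On $\Lambda$, this happens as soon as all dual clusters have diameter less than $k/4$. On the torus, the same condition connects the circuit to at least $L/2$ vertices outside $B_k(u)$. All their ghost edges are closed with probability at most $e^{-c\min(h',1)L}$. We conclude by \eqref{eq:vol}.
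\end{proof}

Let $\bD$ be an ordered tuple of disjoint winding subgraphs of $\Lambda^*$, and put $|\bD|=\sum_i|D_i|$. Delete the edges crossed by $\bD$. The cylinder splits into two \emph{outer} regions, $j$ \emph{middle} regions lying between consecutive graphs, and the \emph{holes} of the graphs. Let $V_{\bD}$ be the union of the middle regions. It has at least $n$ sites. Set
\[
Z(\bD)=(q-1)^jq^{-r}\phi^0_{\Lambda^*}(\bD).
\]
For one Ising interface along a wall, an estimate of the following type appears in \cite{IOSV}.

\begin{lemma}\label{lem:field}
Assume that $hn^{3/2}$ is bounded, and fix $\eps\in(0,\theta)$. Uniformly in $\bD$,
\[
\mu_h[\Stack_{\bD}]\le(1+o(1))\,e^{ChR^2|\bD|}\big(e^{-h(\theta-\eps)|V_{\bD}|}+n^{-\infty}\big)Z(\bD).
\]
If all the $D_i$ are regular, then also
\[
\mu_h[\Stack_{\bD}]\ge(1-o(1))\big(e^{-h(\theta+\eps)|V_{\bD}|}-n^{-\infty}\big)Z(\bD).
\]
\end{lemma}

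\begin{proof}
\emph{Zero field.} If the top and the bottom of $\Lambda$ are wired separately, the dual law is $\phi^0_{\Lambda^*}$. Wiring them together divides the relative weight of a configuration by $q$ exactly when it has a winding dual cluster. By Lemma~\ref{lem:rough}, this changes the normalisation by a factor $1+o(1)$.

Given that the $D_i$ are dual clusters, the same lemma shows that there is no other winding dual cluster, with probability $1-o(1)$. In that case the $j$ clusters between them are all pale with probability $((q-1)/q)^j$. Hence
\begin{equation}\label{eq:zero}
\mu_0[\Stack_{\bD}]=(1+o(1))Z(\bD).
\end{equation}

\emph{An exact formula.} Let $B$ be the set of edges whose duals touch $\bD$, and let $\Delta$ be the set of their endpoints. Prescribing the dual clusters $\bD$ fixes the state of every edge of $B$. The open ones connect the sites of $\Delta$ along each boundary component of each region.

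Let $\Conn$ be the event that, in every middle region, the two boundary components are connected to each other. Call a colouring $s$ of $\Delta$ \emph{allowed} if it is constant on each region, equal to $1$ on the outer regions, and different from $1$ on the middle regions. Then $\Stack_{\bD}$ is the event that $B$ has the prescribed state, $\Conn$ holds, and $\sigma_\Delta$ is allowed.

Using only edges outside $B$, let $K_s$ be the set of sites connected to $\{u\in\Delta:s_u\ne1\}$. Recolouring $K_s$ with colour $1$ gives
\begin{equation}\label{eq:exact}
\mu_h[\Stack_{\bD}]=c_B\,\mu_h[\sigma_\Delta\equiv1]\sum_{s\text{ allowed}}\mu_h\big[e^{-h|K_s|}\1_{\Conn}\mid\sigma_\Delta\equiv1\big].
\end{equation}
Here $c_B$ is the product of $p$ over the open edges of $B$ and of $1-p$ over the closed ones. It does not depend on $h$. By Lemma~\ref{lem:rough}, $\Conn$ fails with conditional probability at most $n^Ce^{-\tau n}$. We now compare the factors of \eqref{eq:exact} with their values at $h=0$.

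\emph{The first factor.} We have
\[
\frac{d}{dh'}\log\mu_{h'}[\sigma_\Delta\equiv1]=\sum_{u\in\Lambda}\big(\mu_{h'}[\sigma_u=1\mid\sigma_\Delta\equiv1]-\mu_{h'}[\sigma_u=1]\big).
\]
Every term lies in $[0,1]$. By Lemma~\ref{lem:screen}, it is $n^{-\infty}$ unless $u$ is within distance $R$ of $\Delta$ or of the outside of $\Lambda$. Since $|\bD|\ge n$, it follows that
\[
1\le\frac{\mu_h[\sigma_\Delta\equiv1]}{\mu_0[\sigma_\Delta\equiv1]}\le e^{ChR^2|\bD|}.
\]

\emph{Upper bound on the second factor.} Outside $B$, the conditional law of the edges dominates their law under $\mu_0$. A path from $V_{\bD}$ to the outside of $\Lambda$ meets $\Delta$ before it uses an edge of $B$. So $|K_s|$ stochastically dominates the number of sites of $V_{\bD}$ connected to the outside under $\mu_0$.

Let $X_u$ be the indicator that $u$ is connected to $\partial B_R(u)$. By \eqref{eq:vol}, with probability $1-n^{-\infty}$, every site with $X_u=1$ is connected to the outside. By \eqref{eq:decay} and monotonicity, the conditional mean of $X_u$ given the edges outside $B_{2R}(u)$ is at least $\theta-o(1)$.

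Split $V_{\bD}$ into $CR^2$ classes of sites at mutual distance more than $4R$, and apply Azuma's inequality in each class. This gives $\sum_{u\in V_{\bD}}X_u\ge(\theta-\eps)|V_{\bD}|$, except with probability $CR^2\exp(-c\eps^2n/R^4)$. The conditional expectation in \eqref{eq:exact} is therefore at most $e^{-h(\theta-\eps)|V_{\bD}|}+n^{-\infty}$.

\emph{Lower bound on the second factor.} Assume that the $D_i$ are regular. The holes and the sites within distance $R$ of $\Delta$ contribute at most $CnR^3$ to $|K_s|$. Any other site $u\in V_{\bD}$ belongs to $K_s$ only if it is connected to $\partial B_R(u)$. Compare with the box $B_R(u)$ with colour $1$ outside, and remove the field at the cost of a factor $e^{ChR^2}$. This bounds the probability by $\theta+o(1)$. Since $hnR^3\to0$, Jensen's inequality gives the lower bound
\[
(1-o(1))\,e^{-h(\theta+\eps)|V_{\bD}|}-n^Ce^{-\tau n}.
\]
Dividing \eqref{eq:exact} by its value at $h=0$ and using \eqref{eq:zero} proves both claims.
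\end{proof}

\subsection{The proof of Proposition~\ref{prop:stack}}

Fix $\eps\in(0,\theta)$. We show that
\begin{align}
e^{r\tau n}W(x)&\le(1+o(1))\,I_x\big(h(\theta-\eps),-n^{1/4}\big)+n^{-\infty},\label{eq:up}\\
e^{r\tau n}W(x)&\ge(1-o(1))\,I_x\big(h(\theta+\eps),n^{1/4}\big)-n^{-\infty}.\label{eq:low}
\end{align}
The proposition then follows by summing over $y$, applying Proposition~\ref{prop:product}, and letting $\eps\to0$.

For \eqref{eq:up}, sum the upper bound of Lemma~\ref{lem:field} over the tuples with root in $[0,H)$. By \eqref{eq:vol}, the tuples with $|\bD|=k$ have total $Z$-weight at most $n^Ce^{-ck}$. Since $hR^2\to0$, those with $k>n^{5/4}$ are negligible. For the others, $e^{ChR^2|\bD|}=1+o(1)$. The additive term $n^{-\infty}$ contributes $n^{-\infty}e^{-r\tau n}$, by Lemma~\ref{lem:rough}.

Now apply Lemma~\ref{lem:compare}(ii) to
\[
F(\bD)=\1\{\bD\text{ is disjoint and ordered, with root in }[0,H)\}\,e^{-h(\theta-\eps)|V_{\bD}|}.
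\]
By Proposition~\ref{prop:single}(i), the tuples $\bC$ with an irregular member contribute $n^{-\infty}e^{-r\tau n}$. If $\bC$ is regular and $\widehat F(\bC)\ne0$, then
\[
\Gamma_1(0)\in[-CR,H+CR],\qquad\Gamma_{i+1}-\Gamma_i\ge-CR,\qquad\widehat F(\bC)\le e^{-h(\theta-\eps)\Area(\bC)+ChnR}.
\]
Since $hnR\to0$, vertical translation invariance of $w_x$ gives \eqref{eq:up}.

For \eqref{eq:low}, keep only the regular tuples with root in $[0,H)$ and $n^{1/4}\le\min(\Gamma_{i+1}-\Gamma_i)\le n^2$ for all $i<r$. They are far apart and lie well inside $\Lambda^*$. They also satisfy $|V_{\bC}|\le\Area(\bC)+CnR$. Apply the lower bound of Lemma~\ref{lem:field}, and then Lemma~\ref{lem:compare}(i). The restriction to gaps at most $n^2$ changes $I_x$ by $n^{-\infty}$, because it only cuts the tails of the geometric sums. This proves \eqref{eq:low}.\qed

\section{From stacks to the mass spectrum}\label{sec:spectrum}

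Throughout the first two subsections we assume that
\begin{equation}\label{eq:range}
0<h\le1,\qquad n\ge h^{-1/2},\qquad n^{20}\le L\le e^{c_0n},
\end{equation}
where $c_0>0$ is a small constant and $n$ is large. For $-L/2<y\le L/2$, let $\mathbb T_y$ be the quotient of $\Z^2$ by the lattice generated by $(n,y)$ and $(0,L)$. Its partition function is $\Tr(T^nS^y)$, for a suitable orientation of $S$.

\subsection{Localisation on the torus}

\begin{lemma}\label{lem:vacuum}
For every $y$, we have $|\Tr(Q^nS^y)-1|\le L^Ce^{-cn}$.
\end{lemma}

\begin{proof}
Let $Z_n=\Tr T^n$. The derivative of $\log(Z_n^2/Z_{2n})$ in the field is $2nL$ times the difference between the probabilities of colour $1$ on the two tori. By Lemma~\ref{lem:screen} with $k=\lfloor n/4\rfloor$, it is $O(L^Ce^{-cn})$ for all fields $h'\ge h$.

At the field $h'=n$, the partition function of a graph with $v$ vertices lies between $e^{nv}$ and $(e^n+q-1)^v$. So $\log(Z_n^2/Z_{2n})=O(nLe^{-n})$ there. Integrating from $h$ to $n$, and using $\Tr Q^{2n}\le\Tr Q^n$, we obtain
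\[
\Tr Q^n\le\frac{(\Tr Q^n)^2}{\Tr Q^{2n}}=\frac{Z_n^2}{Z_{2n}}\le1+L^Ce^{-cn}.
\]
The top eigenvector is invariant under $S$, so $|\Tr(Q^nS^y)-1|\le\Tr Q^n-1$.
\end{proof}

\begin{lemma}\label{lem:cut}
Suppose that $\mathbb T_y$ has a primitive period $a$ with $\|a\|_1\le n^4$, oriented so that $a_1\ge n$. With probability at least $1-e^{-cn^2}$, there is an open cycle of colour $1$ in the homology class $a$. If $a=(n,y)$ and $|y|\le2n$, then the joint law of the spins and edges of height at most $M/4$ in absolute value is within $e^{-cn^2}$ of their law under $\mu_{a,h}$, in total variation.
\end{lemma}

\begin{proof}
The torus is the quotient of $\Z^2/a\Z$ by a translation that changes the height by $nL/a_1\ge n^{17}$. Hence $\Lambda_a$ embeds in it.

Divide the heights $[M/2,M]$ into bands of height $n^9$, and examine them from the top. In each band, reveal the highest open winding cycle, if there is one, together with its ghost edges. Stop as soon as one of these ghost edges is open. By \eqref{DOM} and \eqref{eq:decay}, each band contains such a cycle with conditional probability at least $1/2$. So each step succeeds with conditional probability at least $ch\ge cn^{-2}$, and the search fails with probability at most $e^{-cn^2}$. This proves the first claim.

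Run the same search from below in $[-M,-M/2]$. If both searches succeed, the edges between the two cycles have a wired law that dominates their law under $\mu_{a,h}$. On the other hand, the torus law is dominated by $\mu_{a,h}$. So each lattice or ghost edge of height in $[-M/2,M/2]$ has the same marginal under the two laws, up to $2e^{-cn^2}$. In a monotone coupling, all these edges agree with probability $1-e^{-cn^2}$.

Finally, consider a cluster of this region that meets the heights $[-M/4,M/4]$. Either it stays away from the boundary of the region, or it has at least $n^4$ vertices. In the second case it has an open ghost edge, except with probability $e^{-cn^2}$. The colours can therefore be coupled as well.
\end{proof}

\subsection{The trace formula}

Sorting the sectors of the Potts transfer matrix by the number of winding clusters is a standard device in the physics literature; see \cite{RJ}. We need it with uniform error bounds.

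\begin{proposition}\label{prop:trace}
Under \eqref{eq:range},
\[
\sum_ke^{-nE^\alpha_{k,L}}=d_\alpha\sum_{|y|\le2n}W(n,y)+O\big(L^Ce^{-(r\tau+c)n}\big).
\]
\end{proposition}

\begin{proof}
Let $\mathrm{ch}$ be the character of $[\alpha]$. The left side equals
\[
\frac1L\sum_y\frac1{|\mathfrak S|}\sum_{\pi\in\mathfrak S}\mathrm{ch}(\pi)\Tr(Q^nS^y\pi).
\]
The trace $\Tr(T^nS^y\pi)$ is the partition function of $\mathbb T_y$ with the colours permuted by $\pi$ across a vertical seam. Expand it in clusters. For a cluster $G$, let $d(G)\ge0$ generate the group of horizontal winding numbers of its cycles. Its colour must be fixed by $\pi^{d(G)}$. Its weight is therefore $e^{h|G|}+\fix(\pi^{d(G)})$, where $\fix$ counts the fixed points in $\{2,\dots,q\}$. It follows that
\begin{equation}\label{eq:X}
\sum_ke^{-nE^\alpha_{k,L}}=\frac1L\sum_y\Tr(Q^nS^y)\,\E_{\mathbb T_y}[X],
\end{equation}
where
\[
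X=\frac1{|\mathfrak S|}\sum_\pi\mathrm{ch}(\pi)\prod_{G\text{ pale}}\frac{\fix(\pi^{d(G)})}{q-1}.
\]
Note that $|X|\le C$, and that $X=0$ if no pale cluster is winding.

By \eqref{eq:pale} and \eqref{eq:vol}, all pale clusters and all dual clusters have at most $n^4$ vertices, except with probability $L^Ce^{-cn^2}$. We discard the exceptional event. Two independent periods of length at most $n^4$ would have determinant at most $n^8<nL$, which is impossible. So either $X=0$, or all winding pale and dual clusters are in one primitive class $a=(dn,a_2)$, with $d\ge1$ and $\|a\|_1\le n^4$. This vector is determined by $y$ and is the shortest period.

Let $N$ be the number of winding pale clusters. By Lemma~\ref{lem:cut}, we may assume that there is also a cycle of colour $1$ in the class $a$. If $N\ge1$, there are then at least $N+1$ winding dual clusters.

\emph{The value of $X$.} The function $\fix(\pi^d)^N$ is the trace on $(\mathbb C^{q-1})^{\otimes Nd}$ of $\pi$ composed with $N$ disjoint $d$-cycles of the tensor factors. It is thus a linear combination of the characters occurring in this tensor power.

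The $m$-th tensor power is a sum of permutation modules of type $(q-1-i,1^i)$ with $i\le m$. For $m=j$, the value $i=j$ occurs once. By Young's rule \cite{Sag}, such a module contains no copy of $[\alpha]$ if $i<j$, and exactly $d_\alpha$ copies if $i=j$. Hence
\[
X=0\ \text{ if }Nd<j,\qquad X=d_\alpha(q-1)^{-j}\ \text{ if }d=1\text{ and }N=j.
\]

\emph{The negligible tori.} Suppose that $d\ge2$. If $X\ne0$, there are at least $\lceil j/d\rceil+1$ winding dual clusters, and
\[
(\lceil j/d\rceil+1)\|a\|_\infty\ge(j+d)n\ge(r+1)n.
\]
If $d=1$ and $|y|>2n$, then $a=(n,y)$ and $r\|a\|_\infty\ge(r+1)n$. In both cases Lemma~\ref{lem:rough} gives $\E_{\mathbb T_y}|X|\le L^Ce^{-(r+1)\tau n}$.

\emph{The main term.} Let $|y|\le2n$, so that $a=(n,y)$. By Lemma~\ref{lem:rough}, there are at most $r$ winding dual clusters, except with probability $L^Ce^{-(r+1)\tau n}$. On this event, $X$ equals $d_\alpha(q-1)^{-j}$ times the number of stacks. By translation invariance, the expected number of stacks is $L/H$ times the expected number with root in $[0,H)$.

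When pale and dual clusters are small, this last number is determined by the spins and edges of height at most $M/4$ in absolute value. Lemma~\ref{lem:cut} then gives
\[
\E_{\mathbb T_y}[X]=d_\alpha L\,W(n,y)+O\big(L^Ce^{-(r+1)\tau n}\big).
\]
Insert this in \eqref{eq:X}, and use Lemma~\ref{lem:vacuum} and \eqref{eq:Wrough}.
\end{proof}

\subsection{The proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n_1=\lceil h^{-2/3}\rceil$, and define
\[
u_{k,L}=\tfrac12\exp\big(-n_1(E^\alpha_{k,L}-r\tau)\big),\qquad\bar u_k=\tfrac12\exp\big(-\epsilon_{r,\lceil k/d_\alpha\rceil}(\chi\theta^2)^{1/3}\big).
\]
Apply Proposition~\ref{prop:trace} with $n=mn_1$. Whenever $(mn_1)^{20}\le L\le e^{c_0mn_1}$, it gives
\begin{equation}\label{eq:moments}
\sum_ku_{k,L}^m=f(m)+O\big(L^Ce^{-cn_1m}\big).
\end{equation}
Here $f(m)$ does not depend on $L$, and \eqref{eq:Wrough} gives $0\le f(m)\le2^{-m}(mn_1)^C$.

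\emph{The first scale.} Let $L_0=n_1^{40}$. For each fixed $m\ge1$, \eqref{eq:moments} applies at $L=L_0$ when $h$ is small. Proposition~\ref{prop:stack}, with $\eta=m^{3/2}$, shows that
\[
\sum_ku_{k,L_0}^m\to\sum_k\bar u_k^m\qquad\text{as }h\to0.
\]
The measures $\sum_ku_{k,L_0}\delta_{u_{k,L_0}}$ are therefore supported in a fixed bounded interval, and their moments converge. They converge weakly to $\sum_k\bar u_k\delta_{\bar u_k}$. Hence $u_{k,L_0}\to\bar u_k$ for every $k$.

\emph{All larger scales.} Fix $k$ and set $a_0=\bar u_k/2$. For $i\ge0$, let $J_i=n_1^{2^i}$. If $L\in[J_i^{40},J_i^{80}]$, then \eqref{eq:moments} holds for all $m\in[J_i^{1/4},J_i]$. So for $h$ small, independently of $i$, the hypotheses of Lemma~A in the Appendix hold for any two values of $L$ in this interval. Consequently, $\max(u_{k,L},a_0)$ varies by at most $2J_i^{-1/4}$ on the interval.

Consecutive intervals share an endpoint, and $\sum_i2J_i^{-1/4}\le4n_1^{-1/4}$. Thus $\max(u_{k,L},a_0)$ converges as $L\to\infty$, and it stays within $4n_1^{-1/4}$ of its value at $L_0$. For small $h$, it is then larger than $a_0$ for all $L\ge L_0$. So $\lim_Lu_{k,L}$ exists, and this limit tends to $\bar u_k$ as $h\to0$. Taking logarithms proves the theorem.
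\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $G_L(n)$ be the sum in the statement, computed on $\Z\times\Z_L$. The spectral theorem gives
\[
G_L(n)=\sum_kA_{k,L}\,e^{-nE^\alpha_{k,L}},\qquad A_{k,L}\ge0,\qquad\sum_kA_{k,L}=G_L(0).
\]
Suppose that no pale cluster meets both the support of $f$ and that of $f_z$. Apply a uniform element of $\mathfrak S$ to the colours of the clusters meeting the first support. This preserves the law and the value of $f_z$, and it averages $f$ to zero.

By \eqref{eq:pale}, the correlation of $f$ and $f_z$ therefore decays exponentially in the distance, uniformly in $L$. So $G_L(0)$ is bounded, and $G_L(n)$ converges to the sum in the statement along the sequence defining $\mu$. Extract a subsequence along which $A_{1,L},\dots,A_{K,L}$ converge. The remaining terms sum to at most $G_L(0)e^{-nE^\alpha_{K+1,L}}$, and Theorem~\ref{thm:main} concludes the proof.
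\end{proof}

\begin{thebibliography}{IOVW20}
\bibitem[Ale98]{Ale} K. S. Alexander, \emph{On weak mixing in lattice models}, Probab. Theory Related Fields \textbf{110} (1998).
\bibitem[BD12]{BD} V. Beffara and H. Duminil-Copin, \emph{The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$}, Probab. Theory Related Fields \textbf{153} (2012).
\bibitem[CIL10]{CIL} M. Campanino, D. Ioffe and O. Louidor, \emph{Finite connections for supercritical Bernoulli bond percolation in 2D}, Markov Process. Related Fields \textbf{16} (2010).
\bibitem[CIV08]{CIV} M. Campanino, D. Ioffe and Y. Velenik, \emph{Fluctuation theory of connectivities for subcritical random cluster models}, Ann. Probab. \textbf{36} (2008).
\bibitem[D'A23]{DA} L. D'Alimonte, \emph{Entropic repulsion and scaling limit for a finite number of non-intersecting subcritical FK interfaces}, arXiv:2307.14767.
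\bibitem[DG08]{DG} G. Delfino and P. Grinza, \emph{Confinement in the $q$-state Potts field theory}, Nuclear Phys. B \textbf{791} (2008).
\bibitem[DGO26]{DGO} M. Dober, A. Glazman and S. Ott, \emph{Discontinuous transition in 2D Potts: II. Wetting and Brownian watermelon}, arXiv:2604.21669.
\bibitem[DRT19]{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, \emph{Sharp phase transition for random-cluster and Potts models via decision trees}, Ann. of Math. \textbf{189} (2019).
\bibitem[Gri06]{Gri} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem[IOSV22]{IOSV} D. Ioffe, S. Ott, S. Shlosman and Y. Velenik, \emph{Critical prewetting in the 2d Ising model}, Ann. Probab. \textbf{50} (2022).
\bibitem[IOVW20]{IOVW} D. Ioffe, S. Ott, Y. Velenik and V. Wachtel, \emph{Invariance principle for a Potts interface along a wall}, J. Stat. Phys. \textbf{180} (2020).
\bibitem[LT15]{LT} M. Lencs\'es and G. Tak\'acs, \emph{Confinement in the $q$-state Potts model: an RG-TCSA study}, J. High Energy Phys. (2015).
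\bibitem[LTD09]{LTD} L. Lepori, G. Z. T\'oth and G. Delfino, \emph{Particle spectrum of the 3-state Potts field theory: a numerical study}, J. Stat. Mech. (2009).
\bibitem[MW78]{MW} B. M. McCoy and T. T. Wu, \emph{Two-dimensional Ising field theory in a magnetic field: breakup of the cut in the two-point function}, Phys. Rev. D \textbf{18} (1978).
\bibitem[Ott20]{Ott} S. Ott, \emph{Sharp asymptotics for the truncated two-point function of the Ising model with a positive field}, Comm. Math. Phys. \textbf{374} (2020).
\bibitem[OV18]{OV} S. Ott and Y. Velenik, \emph{Potts models with a defect line}, Comm. Math. Phys. \textbf{362} (2018).
\bibitem[RJ07]{RJ} J.-F. Richard and J. L. Jacobsen, \emph{Eigenvalue amplitudes of the Potts model on a torus}, Nuclear Phys. B \textbf{769} (2007).
\bibitem[Rut10]{R10} S. B. Rutkevich, \emph{Two-kink bound states in the magnetically perturbed Potts field theory at $T<T_c$}, J. Phys. A \textbf{43} (2010).
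\bibitem[Rut15]{R15} S. B. Rutkevich, \emph{Baryon masses in the three-state Potts field theory in a weak magnetic field}, J. Stat. Mech. (2015).
\bibitem[Sag01]{Sag} B. Sagan, \emph{The Symmetric Group}, 2nd ed., Springer, 2001.
\end{thebibliography}

\section*{Appendix}

\subsection*{Recovering large eigenvalues from high power sums}

The proof below uses the Bernstein polynomial of a step function, which involves only high powers of its argument.

\begin{lemmaA}
Fix $a_0\in(0,1)$ and $C_0>0$, and set $\delta_0=6^{-1/a_0}$. Let $J$ be a sufficiently large integer, and let $m_0=\lceil J^{1/4}\rceil$. Let $(u_k)$ and $(u'_k)$ be non-increasing, non-negative sequences such that
\[
\sum_ku_k^{m_0}\le1,\qquad\sum_k(u'_k)^{m_0}\le1,
\]
and
\[
\Big|\sum_ku_k^m-\sum_k(u'_k)^m\Big|\le J^{C_0}\delta_0^m\qquad\text{for }a_0J\le m\le J.
\]
Then $|\max(u_k,a_0)-\max(u'_k,a_0)|\le2J^{-1/4}$ for every $k$.
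\end{lemmaA}

\begin{proof}
All terms lie in $[0,1]$. Let $\eta=J^{-1/4}$ and $a\in[a_0,1]$. Set
\[
P(u)=\sum_{aJ\le i\le J}\binom Jiu^i(1-u)^{J-i}.
\]
This polynomial involves only powers between $aJ$ and $J$. The absolute values of its coefficients sum to at most $3^J$. Hence
\begin{equation}\tag{A.1}\label{A1}
\Big|\sum_kP(u_k)-\sum_kP(u'_k)\Big|\le3^JJ^{C_0}6^{-J}\le\tfrac1{10}.
\end{equation}

On $[0,1]$, $P(u)$ is a binomial tail probability. By Hoeffding's inequality, $P(u)\ge1-e^{-2\sqrt J}$ for $u\ge a+\eta$. At most $a_0^{-m_0}$ terms of the first sequence are that large, so
\begin{equation}\tag{A.2}\label{A2}
\#\{k:u_k\ge a+\eta\}\le\sum_kP(u_k)+\tfrac1{10}.
\end{equation}

Next we check that $P(u)\le u^{m_0}/10$ for $0\le u\le a-\eta$. If $u\ge a_0/10$, this follows from Hoeffding's bound $P(u)\le e^{-2\sqrt J}$. If $u<a_0/10$, put $i=\lceil aJ\rceil$. Then
\[
P(u)\le\binom Jiu^i\le(eu/a_0)^i\le u^{m_0}(e/a_0)^{m_0}(e/10)^{a_0J-m_0},
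\]
which is enough for large $J$. Therefore
\begin{equation}\tag{A.3}\label{A3}
\sum_kP(u'_k)\le\#\{k:u'_k>a-\eta\}+\tfrac1{10}.
\end{equation}

The counts are integers, so \eqref{A1}, \eqref{A2} and \eqref{A3} give
\[
\#\{k:u_k\ge a+\eta\}\le\#\{k:u'_k>a-\eta\}.
\]
If $u_k\ge a_0+\eta$, the choice $a=u_k-\eta$ yields $u'_k>u_k-2\eta$. If $u_k<a_0+\eta$, then $\max(u_k,a_0)-\max(u'_k,a_0)\le\eta$ directly. Exchanging the two sequences completes the proof.
\end{proof}

\end{document}
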